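\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rem}{Rem}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\M}{\mathbf{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}

\title{A power saving in the Weyl law for the volume spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

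\begin{document}

\begin{abstract}
We prove that the $p$-widths of mod 2 $k$-cycles in a compact Riemannian
$n$-manifold satisfy the Weyl law with a power-saving remainder, for all
$1\le k<n$. For hypersurfaces in a cube or a flat torus the remainder is
bounded. The proof combines a parametric inequality, which removes excess mass
from a family of cycles, with a Brian\c con--Skoda theorem for equivariant
cochain complexes.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemannian $n$-manifold, possibly with boundary.
Fix $1\le k<n$ and write $d=n-k$. By the work of Almgren \cite{Al}, the space of
mod 2 relative $k$-cycles in $M$ carries a cohomology class $\lambda$ of degree
$d$ that detects sweepouts. A family of cycles on which $\lambda^p\ne0$ is
called a $p$-sweepout. The $p$-width $\omega_p^k(M)$ is the infimum, over all
$p$-sweepouts, of the largest mass of a cycle in the family.

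The widths grow like $p^{d/n}$ (\cite{Gr}, \cite{Gu}). Gromov conjectured that
there is a constant $a=a(n,k)$ for which the remainder
\[
\Rem_p(M)=\omega_p^k(M)-a\Vol(M)^{\frac kn}p^{\frac dn}
\]
is $o(p^{d/n})$. Liokumovich, Marques and Neves \cite{LMN} proved this for
$k=n-1$, and for all $k$ in contractible Euclidean domains. Guth and
Liokumovich \cite{GL} proved it for 1-cycles in 3-manifolds, Staffa \cite{St}
for 1-cycles in all dimensions, and Wu \cite{Wu} recently for all $k$ and $n$.
In these proofs $a$ is the limit of a superadditive sequence, and no rate of
convergence is obtained. We obtain one in every dimension and codimension.
Throughout the paper $b=\max\{1,2d-2\}$.

\begin{theorem}\label{main}
For every compact connected Riemannian $n$-manifold $M$, possibly with
boundary, and every $1\le k<n$,
\[
\Rem_p(M)=O\big(p^{\frac dn-\sigma}\log^bp\big),\qquad
\sigma=\frac{2k}{n(2n+k-2)}.
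\]
\end{theorem}

For 1-cycles in a 3-manifold this reads
\[
\omega_p^1(M)=a(3,1)\Vol(M)^{\frac13}p^{\frac23}+O\big(p^{\frac8{15}}\log^2p\big).
\]
For hypersurfaces the remainder is $O(p^{\frac1{3n}}\log p)$. In the flat case
we can do better.

\begin{theorem}\label{flat}
\textup{(1)} If $M$ is a parallelepiped or a flat torus, then
\[
\Rem_p(M)=O\big(p^{\frac{d-1}{n-1}}\log^{2d-2}p\big).
\]
In particular, for $k=n-1$ the remainder is bounded.

\textup{(2)} If $M$ is a closed flat manifold or a bounded Lipschitz domain in
$\R^n$, then $\Rem_p(M)=O(p^{\frac{d-1}{n-1}}\log^bp)$.
\end{theorem}

\subsection{The expected remainder}
As far as we know, the remainder was previously understood only for some
surfaces whose widths can be computed exactly. These include the round sphere
\cite{CM}, the hemisphere \cite{MK}, and flat 2-tori and their finite quotients
\cite{Su}. On the unit sphere $\omega^1_p=2\pi\lfloor\sqrt p\rfloor$, so the
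remainder is bounded and does not tend to zero. Sun \cite{Su} has announced an
expansion showing the same for a square. These examples and the analogy with
the Laplacian suggest the following statement.

\begin{conjecture}\label{conj}
For every compact $M$ we have $\Rem_p(M)=O(p^{\frac{d-1}n})$.
\end{conjecture}

We do not prove Conjecture \ref{conj} in general. Theorem \ref{flat} gives it
for hypersurfaces in parallelepipeds and flat tori, and up to a factor $\log p$
for hypersurfaces in Euclidean domains. On a curved manifold we lose a power of
$p$ by replacing the metric with a flat one on small cells. For $d\ge2$ we also
lose a power in the last term of Theorem \ref{mass} below.

\subsection{Parametric mass inequality}
To glue sweepouts of pieces of $M$ one has to add chains near the walls between
the pieces, and control their mass. The parametric coarea and isoperimetric
inequalities of \cite{GL} were proposed for this purpose. We use the following
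inequality, in which $N_\ell$ denotes the $\ell$-neighbourhood and families are
continuous in the mass norm.

\begin{theorem}\label{mass}
For every closed connected $M$ there are $C,\ell_0>0$ with the following
property. Let $F$ be a family of $k$-cycles parametrized by a polyhedron $X$ of
dimension at most $m$, where $m\ge1$, and let $0<\ell\le\ell_0$. Then there is a
family $F'$ on $X$, with the same class $\lambda$, such that for every $x\in X$
and every Borel set $U\subset M$
\[
\M(F'(x))\le\M(F(x)\llcorner U)+C\ell^{-d}\Vol\big(N_\ell(M\setminus U)\big)
+Cm\ell^k.
\]
\end{theorem}

The closest earlier result is Wu's \cite[Proposition 5.1]{Wu}, which removes
mass near the faces of a triangulation at the price of a factor $1+\eta$. From
it we take the idea of iterating a deformation in small balls, of which at most
$m$ are exceptional at each parameter. General position is used in a similar
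way by Pitts \cite{Pi} and Guth \cite{Gu}. It matters for us that the
coefficient of the first term is exactly one, and that $U$ may depend on $x$.

\subsection{Subadditivity}
A rate of convergence requires an inequality opposite to superadditivity. From
a $p$-sweepout of one cube we must build an $Np$-sweepout of $N$ cubes with
little more than $N$ times the mass. Gluing does not do this, since $N$ copies
of a $p$-sweepout glue to a $p$-sweepout.

We encode the sweepout in a lattice model with bounded local interactions. Its
filtered equivariant cochains form a complex over a polynomial ring, and taking
$N$ copies corresponds to taking a tensor power. Over a discrete valuation ring
tensor powers are easy to understand; the knot invariant $\Upsilon$ of
\cite{OSS} is additive for the same reason. To return to the polynomial ring we
prove a statement modelled on the Brian\c con--Skoda theorem, using Bhatt's work
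on derived splinters \cite{Bh}. Derived splinters are applied to the classical
Brian\c con--Skoda theorem in \cite{MMRS}. In our statement the loss is governed
by torsion, and a dyadic induction bounds the torsion by the surface area of
the cube.

\subsection{Organization}
Section \ref{sec:families} collects facts about families of cycles, and Section
\ref{sec:mass} proves Theorem \ref{mass}. Section \ref{sec:BS} contains the
algebraic statement, which is applied to lattice models in Section
\ref{sec:lattice}. Section \ref{sec:cube} treats parallelepipeds, and Section
\ref{sec:weyl} deduces Theorems \ref{main} and \ref{flat}. Of the Weyl laws
listed above we use only the Euclidean one of \cite{LMN}.

\section{Families of cycles}\label{sec:families}

\subsection{Definitions}
Chains and cohomology have coefficients in $\F=\Z_2$. From now on $M$ is closed
and connected. A manifold with boundary is regarded as a Lipschitz domain $\Om$
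in such an $M$. For compact $W\subset M$, let $\cZ(W)$ be the group of
rectifiable $k$-cycles of finite mass supported in $W$. We always give it the
mass norm, in which it is complete. The mass measure $\|z\|$ of a chain has no
atoms. A \emph{family} is a continuous map from a finite polyhedron to the
null-homologous cycles in $\cZ(M)$.

Write $S^n=\R^n\cup\{\infty\}$, and let $\iota$ generate $H^d$ of the space of
flat $k$-cycles in $S^n$. A \emph{chart} $\psi:O\to\R^n$ will always have
bounded convex image. Given a compact $K\subset O$, there is a Lipschitz map
$q:M\to S^n$ of odd degree, equal to $\infty$ outside a compact subset of $O$,
such that $q_\#z=\psi_\#z$ near $\psi(K)$ for every cycle $z$. We call $q$ a
\emph{collapse}. The class of a family $F$ is $\lambda(F)=(q_\#F)^*\iota$. It is
additive in $F$ and does not depend on the collapse. In particular it does not
change if we add to $F$ a family supported in a ball.

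We call $F$ a $p$-sweepout if $\lambda(F)^p\ne0$. The same definitions apply to
relative cycles in $\Om$. The widths are usually defined with flat-continuous
families having no concentration of mass. Mass-continuous families give the
same numbers; see \cite[Section 2]{LMN} and \cite[Lemma 2.3]{Wu}.

\subsection{Interpolation}
We use the Almgren--Pitts interpolation theorem in the following form
(\cite[Section 2]{LMN}, also stated in \cite[Lemma 2.4]{Wu}). Given $M$ and $j$
there are $\delta,C>0$ with this property. Let $X$ be a subcomplex of a cubical
subdivision of $I^j=[0,1]^j$. Let $f$ map the vertices of $X$ to $\cZ(M)$, with
adjacent vertices having values at distance at most $\nu\le\delta$. Then $f$
has a continuous extension to $X$ with oscillation at most $C\nu$ on each cell.
The extension on a cell depends only on the values at its vertices.

\begin{lemma}\label{ext}
Let $W$ be a compact smooth manifold, possibly with boundary, and let $j\ge1$.
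There are $\delta,C>0$ such that every continuous $f:\partial I^j\to\cZ(W)$ with
$\nu=\sup\M(f)\le\delta$ has a continuous extension to $I^j$ with mass at most
$C\nu$.
\end{lemma}

\begin{proof}
Since $W$ is a Lipschitz retract of its double, we may assume that it is
closed. Subdivide $I^j$ so that $f$ oscillates by at most $\nu'\ll\nu$ on each
boundary cell. Interpolate between the values of $f$ at the boundary vertices
and $0$ at the interior vertices. The resulting map $f_1$ has mass at most
$C\nu$, and $\M(f-f_1)\le C\nu'\le\nu/2$ on $\partial I^j$. Repeat with $f-f_1$,
and sum the resulting series.
\end{proof}

Almgren's isomorphism $\pi_j(\cZ(M))\cong H_{k+j}(M)$ \cite{Al} holds in the
mass topology. Indeed, by \cite[Theorem 4.6]{Pi} the flat homotopy groups are
computed by discrete families whose fineness in mass tends to zero.
Interpolation and Lemma \ref{ext} turn such families, and homotopies between
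them, into continuous ones. We need three consequences.
\begin{enumerate}
\item[(A1)] $\cZ(S^n)$ is a $K(\F,d)$. So a family in $S^n$ with $\lambda=0$ is
null-homotopic.
\item[(A2)] The space of cycles in a closed cube is weakly contractible. It is
a retract of $\cZ(S^n)$ on which $\lambda$ vanishes.
\item[(A3)] Every class in $H^d(X)$ equals $\lambda(F)$ for some family $F$ in
$M$. This holds because a connected topological abelian group is weakly a
product of Eilenberg--MacLane spaces, and $q_\#$ is an isomorphism on $\pi_d$.
\end{enumerate}

\begin{lemma}\label{transplant}
Let $\psi:O\to\R^n$ be a chart, and let $K\subset O'\subset O$ with $K$ compact
and $O'$ open. Let $F_0$ and $F$ be families on $X$, in $M$ and $S^n$
respectively, with $\lambda(F_0)=\lambda(F)$. Then there is a family $w$
supported in $O'$ such that $F_0+w=\psi^{-1}_\#F$ on $K$.
\end{lemma}

\begin{proof}
Choose a smooth $h:S^n\to[0,1]$ that vanishes on $\psi(K)$ and equals $1$
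outside a compact subset of $\psi(O')$. Choose regular values $0<t_1<t_2<1$,
and put $W=\{h\le t_2\}$ and $W'=\{h\ge t_1\}$. Let $q$ be a collapse for $K$.
It suffices to write $z=F+q_\#F_0$ as $w+w'$, with $w$ and $w'$ continuous and
supported in $W$ and $W'$, and then to pull $w$ back by $\psi$.

By (A1), $z$ is a finite sum of families of arbitrarily small mass. So it is
enough to prove the following claim by induction on $j$. There are
$\delta_j,C_j$ such that a family $z$ of dimension at most $j$ and mass at most
$\nu\le\delta_j$ splits in this way, with both summands of mass at most
$C_j\nu$.

For $j=0$ the isoperimetric inequality gives $z=\partial A$ with
$\M(A)\le C\nu$. Take $w=\partial(A\llcorner\{h<t\})$ for a good slice
$t\in(t_1,t_2)$.

For $j>0$, triangulate so that $z$ oscillates by at most $\nu'\ll\nu$ on each
simplex, and split $z=w+w'$ on the $(j-1)$-skeleton. Let $\Delta$ be a
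$j$-simplex with a vertex $v$. On $\partial\Delta$ split $z+z(v)=u+u'$ with
masses at most $C_{j-1}\nu'$. The cycle
\[
e=w+w(v)+u=w'+w'(v)+u'
\]
is supported in $W\cap W'$. Extend $u$, $u'$ and $e$ over $\Delta$ by Lemma
\ref{ext}, within $W$, $W'$ and $W\cap W'$ respectively. On $\Delta$ put
$w=w(v)+u+e$ and $w'=w'(v)+u'+e$. These have mass at most $C\nu$, and
$\M(z+w+w')\le C\nu'\le\nu/2$. Repeat with $z+w+w'$ and sum the series.
\end{proof}

\subsection{Widths of open sets}
For open $U\subset M$, let $\omega_p(U)$ be the infimum of $\sup_x\|F(x)\|(U)$
over $p$-sweepouts $F$ of $M$, and put $\omega_0=0$. For a bounded open
$V\subset\R^n$ we use sweepouts of $S^n$ and the Euclidean mass on $V$.
Restriction of cycles to a Lipschitz domain gives
\begin{equation}\label{restrict}
\omega_p^k(\Om)\le\omega_p(\Om).
\end{equation}

The Lusternik--Schnirelmann argument (\cite{Gu}, \cite{LMN}) shows that for
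disjoint open sets $U_i\subset U$ and $\sum p_i\le p$,
\begin{equation}\label{LS}
\omega_p(U)\ge\sum\omega_{p_i}(U_i).
\end{equation}
Suppose also that each $\overline{U_i}$ lies in the domain of a
$(1+\eps)$-bilipschitz chart $\psi_i$ contained in $U$. Applying the same
argument to the images of a sweepout under collapses, we get
\begin{equation}\label{LS2}
\omega_p(U)\ge(1+\eps)^{-k}\sum\omega_{p_i}(\psi_i(U_i)).
\end{equation}
If $U=\Om$ is a Lipschitz domain, \eqref{LS2} also holds with $\omega_p^k(\Om)$
on the left.

For convex $V\subset\R^n$, \eqref{restrict}, \eqref{LS2} and scaling give
$\omega_p(V)=\omega_p^k(V)$. Hence $\omega_p(V)\sim a|V|^{k/n}p^{d/n}$ by
\cite{LMN}. If $Q$ is a parallelepiped, then \eqref{LS} gives
$j^n\omega_p(Q)\le j^k\omega_{j^np}(Q)$. Letting $j\to\infty$ we obtain
\begin{equation}\label{polya}
\omega_p(Q)\le a|Q|^{\frac kn}p^{\frac dn}\quad\text{for all }p.
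\end{equation}

\section{Parametric mass inequality}\label{sec:mass}

In this section constants depend only on $M$. We begin with one cycle in one
ball.

\begin{lemma}\label{local}
There are $s_0,C_0>0$ with the following property. Let $z\in\cZ(M)$, and let $B$
be a ball of radius $s\le s_0$ with $\|z\|(B)\ge C_0s^k$. Then there are a
concentric ball $B'$ with $B\subset B'\subset2B$ and a cycle
$w\in\cZ(\overline{2B})$ such that
\[
\M(w-z\llcorner B')\le\tfrac1{10}\|z\|(B').
\]
\end{lemma}

\begin{proof}
Let $B_t$ be the concentric ball of radius $t$, and put $f(t)=\|z\|(B_t)$. For
almost every $t\in(s,2s)$ the slice $\partial(z\llcorner B_t)$ has mass at most
$f'(t)$. Given $0<\delta\le s$, deform the slice to a cellular cycle of a grid
of size $\delta$ in normal coordinates \cite{Fl}. Fill that cycle in the
$k$-skeleton of the grid, and retract everything to $\overline{2B}$. As
coefficients are mod 2, this gives a filling of mass at most
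$C(\delta f'(t)+s^n\delta^{-d})$.

Choose $\delta$ so that $Cs^n\delta^{-d}=f(t)/20$; then $\delta\le s$ if $C_0$
is large. If no $t$ has a filling of mass at most $f(t)/10$, then
$f'\ge c\,s^{-n/d}f^{1+1/d}$ almost everywhere on $(s,2s)$. Integration gives
$f(s)^{-1/d}\ge c\,s^{-k/d}$, which is false for large $C_0$. So some $t$ has
such a filling, and we let $w$ be its sum with $z\llcorner B_t$.
\end{proof}

Call a Borel function $\phi:M\to[0,1]$ \emph{$\ell$-tempered} if
$\phi(y)\le2\phi(y')$ whenever $\dist(y,y')\le\ell$. Write
$\M_\phi(z)=\int\phi\,d\|z\|$.

\begin{lemma}\label{step}
There are $c,C,\ell_0>0$ with the following property. Let $\ell\le\ell_0$, and
let $F$ be a family on $X$ with $\dim X\le m$. Then there is a family $F'$ on
$X$ with $\lambda(F')=\lambda(F)$ such that, for all $x$ and all
$\ell$-tempered $\phi$,
\begin{align}
\M_\phi(F'(x))&\le\M_\phi(F(x))+Cm\ell^k,\label{step1}\\
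\M_\phi(F'(x))&\le(1-c)\M_\phi(F(x))+C\ell^{-d}\int_M\phi+Cm\ell^k.\label{step2}
\end{align}
\end{lemma}

\begin{proof}
Let $\tau=A\ell^k$, where the constant $A$ is fixed at the end of the proof.
Write $\mu_x=\|F(x)\|$.

\emph{Choice of balls.} Let $\chi(t)=\min\{1,(2-t)_+\}$. Define
$\rho=\rho_x(y)\in(0,\ell]$ by the equation
\[
\int\chi\big(\dist(y,\cdot)/\rho\big)\,d\mu_x+\tau\rho/\ell=\tau.
\]
The left side is continuous and strictly increasing in $\rho$. So $\rho_x(y)$ is
continuous on $X\times M$, and hence bounded away from zero. It is 1-Lipschitz
in $y$, since moving $y$ by $\delta$ and increasing $\rho$ by $\delta$ does not
decrease the left side. Moreover,
\begin{equation}\label{rho}
\mu_x(B(y,\rho))\le\tau,\qquad\text{and}\qquad
\mu_x(B(y,2\rho))\ge\tau/2\ \text{ if }\rho<\ell/2.
\end{equation}

For each $s=2^{-j}\ell$ choose a maximal $s$-separated set, and consider the
balls $B=B(y,s)$ centred at its points. Say that $B$ \emph{fits} at $x$ if
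$100\le\rho_x(y)/s\le400$. Say that it \emph{nearly fits} if
$50\le\rho_x(y)/s\le500$. We discard the balls that never nearly fit, and
finitely many remain.

Because $\rho_x$ is 1-Lipschitz, the balls that fit at $x$ cover $M$. For the
same reason, if $B_1$ and $B_2$ nearly fit at $x$ and $3B_1$ meets $3B_2$, then
their radii agree within a factor $16$. Each ball has a bounded number of
neighbours in this sense. So we can colour the balls with a bounded number of
colours, independently of $x$, so that balls of one colour that nearly fit at
the same $x$ have disjoint triples.

\emph{The deformation.} We treat one colour at a time. Let $F_1=F$, and suppose
that $F_i$ is defined. Embed $X$ piecewise linearly in a Euclidean space. To
each ball $B$ of colour $i$ assign a generic translate of a fine cubical grid.
The intersections of $X$ with the open cubes of this grid are the
\emph{pieces} of $B$.

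By general position, no point of $X$ lies on the walls of $m+1$ of these grids.
Hence there are continuous functions $\chi_B:X\to[0,1]$, vanishing on the walls
of the grid of $B$, such that at each $x$ we have $\chi_B(x)<1$ for at most $m$
balls of colour $i$. We take the grids so fine that two things hold. First, if
$B$ fits at one point of a piece of $B$, then it nearly fits at all of them.
Second, $F_i$ oscillates on each piece by at most $\eta=C_0s_{\min}^k/10$, where
$s_{\min}$ is the smallest radius.

Pick a point $x_P$ in each piece $P$ of $B=B(y,s)$. Call $P$ \emph{selected} if
$B$ fits at some point of $P$ and $\|F_i(x_P)\|(B)\ge C_0s^k$. For a selected
piece, Lemma \ref{local} applied to $F_i(x_P)$ gives a ball $B'$ and a cycle
$w_P$. Put $m_P=\|F_i(x_P)\|(B')$. We check below that $\M(w_P)\le C\tau$.

If $\ell_0$ is small, Lemma \ref{ext} gives a path $\gamma_P$ from $0$ to $w_P$
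with mass at most $C\M(w_P)$. There is a retraction $M\to\overline{2B}$ with
uniformly bounded Lipschitz constant, so we may take the path in
$\cZ(\overline{2B})$. Define
\[
F_{i+1}(x)=F_i(x)+\sum\gamma_P(\chi_B(x)),
\]
where the sum runs over the balls $B$ of colour $i$ for which $x$ lies in a
selected piece $P$ of $B$. This is a family with the same class as $F_i$, and
at each $x$ the added terms have disjoint supports.

By \eqref{rho} and induction on $i$, we have $\|F_i(x)\|(3B)\le C\tau$ whenever
$B$ nearly fits at $x$. Indeed, only a bounded number of the added terms meet
$3B$, and there are a bounded number of colours. This justifies the bound on
$\M(w_P)$. Let $F'$ be the family obtained after the last colour.

\emph{Estimates.} Fix $x$ and $\phi$, and omit $x$ from the notation. Put
$\phi_B=\inf_{3B}\phi$. If $B$ nearly fits, then $\phi\le2\phi_B$ on $3B$. Call
$B$ \emph{exceptional} if $\chi_B(x)<1$. Call it \emph{used} if it is not
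exceptional and $x$ lies in a selected piece $P$ of $B$. Let
$\Gamma=\sum\phi_Bm_P$, summed over the used balls of all colours.

An exceptional ball contributes a term of mass at most $C\tau$. For a used ball
we have $\M_\phi(w_P)\le3\phi_Bm_P$, and adding $w_P$ changes $\M_\phi$ by at
most
\[
-\phi_B(m_P-\eta)+2\phi_B(\eta+m_P/10)\le-\phi_Bm_P/2.
\]
Therefore
\begin{equation}\label{gain}
\M_\phi(F')\le\M_\phi(F)-\Gamma/2+Cm\tau,\qquad
\M_\phi(F_i-F)\le3\Gamma+Cm\tau.
\end{equation}
This proves \eqref{step1}.

Let $B$ be a ball of colour $i$ and radius $s_B$ that fits. If it is
exceptional, we use $\mu_x(B)\le\tau$. Otherwise $\|F_i\|(B)$ is at most $2m_P$
if $B$ is used, and at most $2C_0s_B^k$ if it is not. We sum over the balls
that fit, and use \eqref{gain} to pass from $F_i$ to $F$. This gives
\begin{equation}\label{cover}
\M_\phi(F)\le C(\Gamma+m\tau)+4C_0\sum_{B\text{ fits}}\phi_Bs_B^k.
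\end{equation}

In the last sum, the balls with $\rho_x(y)\ge\ell/2$ have radius comparable to
$\ell$, and they contribute at most $C\ell^{-d}\int\phi$. For each of the
others, \eqref{rho} gives a ball $B(y,2\rho)\subset800B$ of mass at least
$\tau/2$, on which $\phi\ge\phi_B/2$. For a fixed radius these balls have
bounded overlap. Summing over the radii, the others contribute at most
$C_1\ell^k\M_\phi(F)/\tau$, where $C_1$ does not depend on $A$.

Take $A=8C_0C_1$. Then \eqref{cover} gives
$\M_\phi(F)\le C(\Gamma+m\ell^k+\ell^{-d}\int\phi)$, and \eqref{step2} follows
from \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
Fix an integer $t$ with $(1-c)^t\le2^{-d-2}$, and put $\ell_j=2^{-j}\ell$.
Choose $J$ so large that $(J+1)2^{-(d+1)J}\sup\M(F)\le\ell^k$. Let $F^J=F$.
Obtain $F^j$ from $F^{j+1}$ by applying Lemma \ref{step} $t$ times at scale
$\ell_j$, and put $F'=F^0$.

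Fix $x$ and $U$, and omit $x$. If $U=M$, use \eqref{step1} with $\phi=1$.
Otherwise let $\delta(y)=\dist(y,M\setminus U)$ and define
\begin{gather*}
R_j=(d+1)\sum_{i\ge j}(i+1)\ell_i,\qquad U_j=\{\delta\ge R_j\},\\
\phi=2^{-(\delta-R_0)_+/\ell},\qquad\phi_j=2^{-(R_j-\delta)_+/\ell_j}.
\end{gather*}
Both $\phi$ and $\phi_j$ are $\ell_j$-tempered, and $R_0\le C\ell$. Put
$\beta_j=\M_\phi(F^j)$ and $\mathcal E=\ell^{-d}\int\phi+m\ell^k$. By
\eqref{step2} we have $\beta_j\le2^{-d-2}\beta_{j+1}+C2^{jd}\mathcal E$. Hence
\[
\beta_j\le2^{-(d+1)(J-j)}\beta_J+C2^{jd}\mathcal E,\qquad\text{and so}\qquad
\sum_{j=0}^J2^{-(d+1)j}\beta_j\le C\mathcal E.
\]

We have $\phi_j=1$ on $U_j$, and $\phi_j\le2^{-(d+1)(j+1)}\phi$ outside
$U_{j+1}$. So \eqref{step1} applied to $\phi_j$ gives
\[
\|F^j\|(U_j)\le\|F^{j+1}\|(U_{j+1})+2^{-(d+1)(j+1)}\beta_{j+1}+Cm\ell_j^k.
\]
Since $\phi=1$ outside $U_0$, and $U_J\subset U$, summation gives
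\[
\M(F')\le\|F^0\|(U_0)+\beta_0\le\|F\|(U)+C\mathcal E.
\]

Finally, choose a maximal $\ell$-separated set $\{y_i\}$ in $M\setminus U$. Then
$\phi\le C\sum2^{-\dist(\cdot,y_i)/\ell}$, and each summand has integral at most
$C\ell^n$. So $\int\phi\le C\Vol(N_\ell(M\setminus U))$.
\end{proof}

\section{A Brian\c con--Skoda theorem for complexes}\label{sec:BS}

Let $R$ be a polynomial ring over $\F$ in $s$ variables, with fraction field
$\K$. By a \emph{complex} we mean an $R$-module $K$ with an $R$-linear map $D$
satisfying $D^2=0$. No grading is needed, and there are no signs in
characteristic 2. A class in $H(K\otimes\K)$ is \emph{integral} if it comes
from $H(K)$. The letter $V$ will denote a discrete valuation ring with
$R\subset V\subset\K$.

We use two results of Bhatt \cite{Bh}. Let $\cY\to\Spec R$ be proper and
surjective.
\begin{enumerate}
\item[(B1)] There is a finite surjective map $\cY'\to\cY$ for which pullback is
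zero on $H^j(\cY,\cO)$ for all $j>0$.
\item[(B2)] The map $R\to\mathbf R\Gamma(\cY,\cO)$ has a left inverse in the
derived category of $R$.
\end{enumerate}
Statement (B2) combines Bhatt's theorem that splinters in positive
characteristic are derived splinters with Hochster's theorem \cite{Ho} that $R$
is a splinter.

\begin{proposition}\label{BS}
Let $K$ be a complex that is free of finite rank. Let $e\in H(K\otimes\K)$ and
$0\ne c\in R$. Suppose that
\begin{enumerate}
\item $e^{\otimes N}\in H(K^{\otimes N}\otimes\K)$ is integral for some $N\ge1$;
\item $c$ annihilates the torsion of $H(K\otimes V)$ for every $V$;
\item there is a chain map $\Theta:K\to K$ that sends $H(K\otimes\K)$ into
$\K e$ and sends $e$ to $ce$.
\end{enumerate}
Then $c^{2s}e$ is integral.
\end{proposition}

\begin{proof}
We may assume $e\ne0$. Consider three nested subspaces of $K\otimes\K$: the
coboundaries, the cocycles representing multiples of $e$, and all cocycles.
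They define a $\K$-point of a flag variety over $R$. Let $\cY$ be the
normalization of the closure of this point. It is a normal variety of dimension
$s$, projective and birational over $\Spec R$. The three subspaces extend to
subbundles
\[
\mathcal B\subset\mathcal P\subset\mathcal N\subset K\otimes\cO_\cY.
\]
Then $\mathcal N=\ker D$, the image of $D$ lies in $\mathcal B$, and
$\Theta\mathcal N\subset\mathcal P$, because these relations hold generically.
The class $e$ is a rational section of the line bundle
$\cL=\mathcal P/\mathcal B$, on which $\Theta$ acts by $c$.

\emph{Local statements.} Let $V$ be the local ring at a point of $\cY$ of
codimension one. Write $e=ge_0$, where $g\in\K$ and $e_0$ generates $\cL_V$.
There is a linear map $\zeta:K\otimes V\to V$ that vanishes on $\mathcal B_V$
and has $\zeta(e_0)=1$. It is a chain map. Applying $\zeta^{\otimes N}$ to an
integral representative of $e^{\otimes N}$ gives $g^N\in V$. Hence $g\in V$.

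The torsion of $H(K\otimes V)$ is $\mathcal B_V/D(K\otimes V)$. So by (2) the
rational map $cD^{-1}:\mathcal B\to(K\otimes\cO)/\mathcal N$ is regular over
$V$. Since $\cY$ is normal, both $e$ and $cD^{-1}$ are regular everywhere. In
particular, over an affine open set, $c$ times a section of $\mathcal B$ is a
coboundary. All these properties persist on any integral finite cover of $\cY$.

\emph{Patching.} Cover $\cY$ by $s+1$ affine open sets. This is possible because
$s+1$ suitable sections of an ample line bundle have no common zero. Let
$\check C^j$, $0\le j\le s$, denote the alternating \v Cech cochains of this
cover, with coboundary $\delta$.

We show by induction on $j\le s$ that, after passing to an integral finite
cover of $\cY$, there are $f_i\in\check C^i(K\otimes\cL^{-1})$, $0\le i\le j$,
with these properties:
\begin{itemize}
\item $f_0$ takes values in $\mathcal P\otimes\cL^{-1}$, and its image in
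$\cL\otimes\cL^{-1}=\cO$ is $c^{2j}$;
\item $Df_i=\delta f_{i-1}$ for $1\le i\le j$.
\end{itemize}

For $j=0$, lift the function $1$ on each open set. Given $f_0,\dots,f_j$, note
that $D\delta f_j=0$. Replace each $f_i$ by $\Theta f_i$. Now $\delta f_j$ takes
values in $\mathcal P\otimes\cL^{-1}$, and its image is a \v Cech cocycle
$o\in\check C^{j+1}(\cO)$. If $j=0$ then $o=0$. If $j>0$, use (B1) to pass to a
cover on which $o=\delta o'$. Then add to $f_j$ a lift of $o'$ to
$\mathcal P\otimes\cL^{-1}$; this does not change $Df_j$. In both cases
$\delta f_j$ now takes values in $\mathcal B\otimes\cL^{-1}$. After multiplying
all $f_i$ by $c$, we can solve $Df_{j+1}=\delta f_j$. This completes the
induction.

Multiply $f_0+\dots+f_s$ by the section $e$ of $\cL$. The result is a cocycle
$f$ of $K\otimes_R\check C(\cO)$ for the differential $D+\delta$. The generic
fibre of the final cover is $\Spec\K'$ for a finite extension $\K'$ of $\K$. So
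$\check C(\cO)\otimes\K$ is a resolution of $\K'$, and the generic class of $f$
is read off from its term of \v Cech degree zero. It equals $c^{2s}e\otimes1$.

Tensoring with $K$ preserves quasi-isomorphisms between bounded complexes of
$R$-modules. So the left inverse in (B2) gives a map
$H(K\otimes\check C(\cO))\to H(K)$ compatible with localization. It sends $f$ to
a class whose image in $H(K\otimes\K)$ is $c^{2s}e$.
\end{proof}

\section{Lattice models}\label{sec:lattice}

Let $G=\{\pm1\}^r\subset T=(S^1)^r$. Then $H^*(BG)=\F[x_1,\dots,x_r]$ is a free
module over $S=H^*(BT)=\F[y_1,\dots,y_r]$, where $y_i=x_i^2$. The square-free
monomials form a basis.

Let $E$ be the cone over a finite free simplicial $G$-complex. Let $L$ be a
power of $2$, and let $\Lambda=\{0,\dots,L-1\}^n$. For $\alpha\in\Z^n$ write
$[\alpha]=\{\beta\in\Z^n:|\beta-\alpha|_\infty\le1\}$. A \emph{lattice model of
height $A\ge1$} consists of functions
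\[
H_\alpha:E^{[\alpha]}\to\{0,1,\dots,A\},\qquad[\alpha]\subset\Lambda,
\]
which are invariant under the diagonal action of $G$ and whose sublevel sets
are compact subpolyhedra. Put $Y=E^\Lambda$ and $H=\sum H_\alpha$. On $Y^N$ let
$H^{(N)}$ be the sum of $H$ over the factors.

\begin{theorem}\label{lattice}
Let $\xi\in S$ be homogeneous and let $h$ be an integer. If $\xi\ne0$ in
$H_G^*(\{H\le h\})$, then for every $N\ge1$
\[
\xi^N\ne0\quad\text{in}\quad
H_G^*\big(\{H^{(N)}\le N(h+C(n)r^2AL^{n-1})\}\big).
\]
\end{theorem}

\subsection{Filtered cochains}
We use the singular Cartan model \cite{Fr}. For a $T$-space $Z$, the coordinate
circles of $T$ act on the normalized singular cochains $C^*(Z)$ by derivations
$a_i$ of degree $-1$. The $S$-module $H_T^*(Z)$ is naturally the cohomology of
$C^*(Z)\otimes S$, with differential the coboundary plus $\sum y_ia_i$.

Suppose that $Z$ is a compact polyhedron. Let $H:Z\to\Z_{\ge0}$ be a bounded
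invariant function whose sublevel sets are compact subpolyhedra. Put $R=S[t]$
and
\[
K(Z)=\bigoplus_{j\in\Z}t^{-j}\,C^*(Z,\{H<j\})\otimes S.
\]
This is a complex of free $R$-modules, and
$H(K(Z)[t^{-1}])=H_T^*(Z)[t^{\pm1}]$. It has the following properties.
\begin{enumerate}
\item[(K1)] A class $\zeta\in H_T^*(Z)$ vanishes on $\{H<j\}$ if and only if
$t^{-j}\zeta$ comes from $H(K(Z))$.
\item[(K2)] A $T$-map $f:Z_1\to Z_2$ that increases $H$ by at most $\eps$
induces a chain map $t^\eps f^*:K(Z_2)\to K(Z_1)$.
\item[(K3)] $K(Z)$ is homotopy equivalent to a free complex of finite rank. If
$Z_1\times Z_2$ carries the function $H_1+H_2$, the cross product gives a
homotopy equivalence $K(Z_1)\otimes_RK(Z_2)\simeq K(Z_1\times Z_2)$.
\end{enumerate}
The first two follow from the definition. For (K3), reduce modulo $(y,t)$. The
cohomology becomes $\bigoplus_jH^*(\{H\le j\},\{H<j\})$, which has finite
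dimension. The remaining terms of the differential either lower the cochain
degree or raise the finite filtration. So the homological perturbation lemma
gives a minimal model of finite rank. By excision and the K\"unneth theorem the
cross product is an isomorphism on cohomology modulo $(y,t)$, and hence an
isomorphism of minimal models.

For a $G$-space $Y$ write $Y'=T\times_GY$, so that $H_T^*(Y')=H_G^*(Y)$. We give
$T/G$ the function $H=0$. Then $K(T/G)$ is homotopy equivalent to the free
module $H^*(BG)[t]$ with zero differential.

\subsection{Sliding a wall through the lattice}
For a dyadic subcube $D\subset\Lambda$ of side $s$, put $Y_D=E^D$ and
$H_D=\sum_{[\alpha]\subset D}H_\alpha$. The next lemma says that the action of
$G$ nearly extends to $T$.

\begin{lemma}\label{slide}
There is a continuous map $T\times Y_D\to Y_D$, written
$(\theta,y)\mapsto\theta*y$, such that $1*y=y$,
\[
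(\theta g)*y=\theta*(gy)=g(\theta*y)\quad\text{for }g\in G,
\]
and $H_D(\theta*y)\le H_D(y)+3rAs^{n-1}$.
\end{lemma}

\begin{proof}
For $0\le j<s$ define an odd function $\chi_j:S^1\to[-1,1]$ as follows. On the
upper half circle it equals $1$ for angles up to $\pi j/s$, equals $-1$ for
angles from $\pi(j+1)/s$ on, and is linear in between. Suppose that
$\alpha\in D$ lies in the $j$th layer of $D$ with respect to the first
coordinate. To obtain $(\theta*y)_\alpha$, apply to $y_\alpha$ the element
$(\operatorname{sgn}\chi_j(\theta_i))_{i=1}^r$ of $G$. Then scale towards the
cone point by the factor $\prod_i|\chi_j(\theta_i)|$. This is continuous and
satisfies the stated identities.

For each $i$ there is a layer $j_i$ such that $j\mapsto\chi_j(\theta_i)$ is
constant and equal to $\pm1$ on each side of it. If $[\alpha]$ meets none of
these $r$ layers, then $\theta*y$ and $y$ differ on $[\alpha]$ by a single
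element of $G$. So $H_\alpha$ is unchanged, except for at most $3rs^{n-1}$
values of $\alpha$.
\end{proof}

Given spaces $Y_1,\dots,Y_N$ of the form $Y_D$, we obtain $T$-maps
\[
\Big(\prod Y_i\Big)'\xrightarrow{\ \kappa\ }T/G\times\prod Y_i'
\xrightarrow{\ \mu\ }\Big(\prod Y_i\Big)'.
\]
They are defined by
\[
\kappa[\theta,(y_i)]=\big([\theta],([\theta,y_i])\big),\qquad
\mu\big([\theta],([\theta_i,y_i])\big)=\big[\theta,((\theta^{-1}\theta_i)*y_i)\big].
\]
The identities in Lemma \ref{slide} show that $\mu$ is well defined and that
$\mu\kappa$ is the identity. Give each product the sum of the functions on its
factors. Then $\kappa$ preserves the function, and $\mu$ increases it by at most
$3rAs^{n-1}$ for each factor of side $s$.

\begin{lemma}\label{torsion}
There is an integer $\beta\le C(n)rAL^{n-1}$ such that $t^\beta$ annihilates the
torsion of $H(K(Y')\otimes V)$ for every $V$.
\end{lemma}

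\begin{proof}
A free complex of finite rank over $V$ is a direct sum of copies of $V$ and of
two-term complexes $V\xrightarrow{g}V$ with $g\ne0$. Its torsion is annihilated
by $c$ exactly when every such $g$ divides $c$. In that case $c$ acts
null-homotopically on each two-term summand. So if $c$ annihilates the torsion
of several complexes, it annihilates the torsion of their tensor product.

Let $\beta(s)$ be the least exponent that works for all $Y_D$ of side $s$ and
all $V$. For $s=1$ we have $H_D=0$ and $Y_D$ is $G$-contractible, so
$\beta(1)=0$. For $s>1$, cut $D$ into $2^n$ dyadic cubes $D_i$. Then
$Y_D=\prod Y_{D_i}$ and $0\le H_D-\sum H_{D_i}\le CAs^{n-1}$. By (K2) and (K3),
the maps $\mu$ and $\kappa$ give chain maps
\[
K(Y_D')\to K(T/G)\otimes\bigotimes_iK(Y_{D_i}')\to K(Y_D')
\]
whose composition is homotopic to $t^\eps$, with $\eps\le CrAs^{n-1}$. Hence
$\beta(s)\le\beta(s/2)+CrAs^{n-1}$. Since $n\ge2$, summing over $s$ proves the
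lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
Let $K=K(Y')$ and $\eps=3rAL^{n-1}$. We may assume that $\beta\ge\eps$ in Lemma
\ref{torsion}. Let $\pi:H^*(BG)\to S$ be the $S$-linear map that fixes $1$ and
kills the other square-free monomials. Compose $t^{N\eps}\mu^*$ with $\pi$ on
the factor $K(T/G)$. This gives a chain map
\[
\Theta_N:K\big((Y^N)'\big)\to K^{\otimes N}.
\]
Since $Y$ is $G$-contractible, inverting $t$ identifies the cohomology of the
source with $H^*(BG)[t^{\pm1}]$. The map $\mu$ commutes with the projections to
$T/G$. Therefore
\begin{equation}\label{theta}
\Theta_N(\zeta)=t^{N\eps}\pi(\zeta)\cdot1^{\otimes N}\qquad
\text{for }\zeta\in H^*(BG).
\end{equation}

Put $j=h+1+2(r+1)\beta$, and suppose that $\xi^N$ vanishes on
$\{H^{(N)}<N(j+\eps)\}$. Let $e=t^{-j}\xi\cdot1$. By (K1) and \eqref{theta},
$e^{\otimes N}$ is integral. We apply Proposition \ref{BS} to a finite model of
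$K$, with $s=r+1$ and $c=t^\beta$. Condition (2) is Lemma \ref{torsion}.
Condition (3) holds for $\Theta=t^{\beta-\eps}\Theta_1$ by \eqref{theta}.

It follows that $t^{-h-1}\xi$ is integral. The module $H(K[t^{-1}])$ is torsion
free, so it injects into $H(K\otimes\K)$. By (K1), $\xi$ vanishes on
$\{H\le h\}$, which is a contradiction. Since $j+\eps\le h+Cr^2AL^{n-1}$, the
theorem follows.
\end{proof}

\section{Widths of a parallelepiped}\label{sec:cube}

To apply Theorem \ref{lattice} we need to express $\lambda$ through a small
number of classes of degree one. For $d=2$, regular sequences of the kind used
below appear in Quillen's work \cite{Qu}.

\begin{lemma}\label{split}
Let $X$ be a finite polyhedron, and let $\lambda\in H^d(X)$ satisfy
$\lambda^p\ne0$. Then there are a number $r\le C(d)\log^{d-1}(2p)$, a homogeneous
polynomial $u\in\F[x_1,\dots,x_r]$ of degree $d$, and a finite polyhedron $X'$
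with maps to $X$ and to $BG$, such that on $X'$ we have $\lambda=u$ and
$u^p\ne0$.
\end{lemma}

\begin{proof}
For $d=1$ take $r=1$ and $X'=X$. Let $d\ge2$ and $B=K(\F,d)$. By Serre's theorem
\cite{Se}, $H^*(B)$ is a polynomial ring. As generators we may take the Milnor
basis operations \cite{Mi} of excess less than $d$, applied to the fundamental
class. They are indexed by the non-increasing vectors
$v=(2^{a_1},\dots,2^{a_{d-1}},1)$. The operation indexed by $v$ is additive. It
sends a product of $d$ classes of degree one to their monomial symmetric
function $m_v$.

Let $v_1,\dots,v_s$ index the generators of degree at most $dp+1$, so that
$s\le C\log^{d-1}(2p)$. Take $s$ blocks $x^{(1)},\dots,x^{(s)}$ of $d$ variables
each, so $r=ds$, and put $u=\sum_ix^{(i)}_1\cdots x^{(i)}_d$. Under the map
$u:BG\to B$, the $j$th generator pulls back to $g_j=\sum_im_{v_j}(x^{(i)})$.

Give the variables of the $i$th block the weights $v_i/|v_i|$, where $|\cdot|$
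is the Euclidean norm. By the Cauchy--Schwarz inequality, the unique monomial
of largest weight in $g_j$ is $(x^{(j)})^{v_j}$. These monomials are pairwise
coprime, so $g_1,\dots,g_s$ is a regular sequence. Hence $H^*(BG)$ is free over
the subring $A_1\subset H^*(B)$ generated by the first $s$ generators.

Let $X''$ be the homotopy fibre product of $X$ and $BG$ over $B$. Since $B$ is
simply connected, the Eilenberg--Moore spectral sequence \cite{Mc} converges
from $\operatorname{Tor}_{H^*(B)}(H^*(X),H^*(BG))$ to $H^*(X'')$. This Tor is
the Koszul homology of $H^*(X)\otimes_{A_1}H^*(BG)$ with respect to the
remaining generators, all of which have degree greater than $dp+1$. So in total
degrees at most $dp$ it is concentrated in $\operatorname{Tor}_0$, and there it
contains $H^*(X)$. Thus $\lambda^p\ne0$ on $X''$. Let $X'\to X''$ be a finite
polyhedron carrying a homology class on which $\lambda^p$ is nonzero.
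\end{proof}

\begin{theorem}\label{cube}
For every open parallelepiped $Q\subset\R^n$ there is $C$ such that, for all
$p\ge1$,
\[
0\le a|Q|^{\frac kn}p^{\frac dn}-\omega_p(Q)\le
Cp^{\frac{d-1}{n-1}}\log^{2d-2}(2p).
\]
\end{theorem}

\begin{proof}
The first inequality is \eqref{polya}. For the second we may assume that $p$ is
large and, by monotonicity, even. After a linear change of coordinates,
$Q=(0,1)^n$ and $\R^n$ carries a constant metric. Let $L\ge4$ be a power of $2$,
to be chosen. For $\alpha\in\Lambda$ let $Q_\alpha=\alpha+[0,1)^n$.

Apply Theorem \ref{mass} to the torus $\R^n/\Z^n$ and rescale. We find a constant
$C$ and an integer $A$, depending only on the metric, with the following
property. On every sufficiently large torus tiled by the unit cells, the
theorem holds with $\ell=1$, and for every union $U$ of cells it gives
\begin{equation}\label{cells}
\M(F'(x))\le\|F(x)\|(U)+A\cdot\#\{\text{cells not in }U\}+Cm.
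\end{equation}

\emph{From cycles to a lattice model.} Take a $p$-sweepout $F$ of $S^n$ whose
mass on $LQ$ is at most $h_0=L^k\omega_p(Q)+1$. By Lemma \ref{split} we may
assume that it is defined on $\tilde X/G$, where $\tilde X$ is a finite free
$G$-complex, and that $\lambda(F)=u$. Subdivide $\tilde X$ so that $F$ oscillates
on each simplex by at most $L^{-n}$ in the mass on $LQ$.

For $e\in\tilde X$, let $h_\alpha(e)$ be the maximum of $L^n\|F\|(Q_\alpha)$ over
the smallest closed simplex containing $e$, rounded up to an integer. Let $E$
be the cone over $\tilde X$, and define
\[
H_\alpha\big((e_\beta)_{\beta\in[\alpha]}\big)=
\begin{cases}
\min\{h_\alpha(e),AL^n\}&\text{if all $e_\beta$ equal one point }e\in\tilde X,\\
AL^n&\text{otherwise.}
\end{cases}
\]
This is a lattice model of height $AL^n$. On the diagonal copy of $\tilde X$ in
$Y$ we have $H\le L^n(h_0+2)$, and $u^p\ne0$ there. Since $p$ is even,
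$u^p\in S$. By Theorem \ref{lattice}, for every $N$ the class $u^{Np}$ is
nonzero in $H_G^*(W)$, where
\[
W=\{H^{(N)}\le NL^nh_1\}\subset Y^N,\qquad h_1=h_0+Cr^2L^{n-1}.
\]

\emph{From the lattice model to cycles.} Take $N=j^n$ with $j$ large. Tile the
torus $\T=\R^n/jL\Z^n$ by $N$ translates of $[0,L]^n$, and identify each of them
with $[0,L]^n$. Put $m=dNp$, and let $\tilde B$ be a finite skeleton of $EG$ of
dimension greater than $m$. By (A3) there is a family $F_0$ in $\T$,
parametrized by $\tilde B/G$, with class $u$.

On $(\tilde X\times\tilde B)/G$ the families $F(e)$ and $F_0(\omega)$ have the
same class. So Lemma \ref{transplant} gives families $w_i(e,\omega)$, supported
in the $i$th cube, such that
\[
F_0(\omega)+w_i(e,\omega)=F(e)\quad\text{on }[1,L-1]^n.
\]
By (A2) we can extend $w_i$ to $(E\times\tilde B)/G$, keeping it supported in
the closed cube.

We next split cycles in $[0,L]^n$ linearly into pieces supported in the closed
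cells. Fix a coordinate. For $0\le l<L$, let $\pi_l$ be the pushforward by the
map that clamps this coordinate to $[l,l+1]$. When $l>0$, add to $\pi_l$ the
pushforward by the map that sets this coordinate equal to $l$. Then
$\sum_l\pi_l$ is the identity mod 2, as one checks on each slab. Composing these
operators over the $n$ coordinates gives continuous homomorphisms
$\Pi_\alpha:\cZ([0,L]^n)\to\cZ(\overline{Q_\alpha})$ whose sum is the identity.

For $y=(e^i_\alpha)\in W$ and $\omega\in\tilde B$, define
\[
z(y,\omega)=F_0(\omega)+\sum_{i=1}^N\sum_{\alpha\in\Lambda}
\Pi_\alpha w_i(e^i_\alpha,\omega).
\]
This is a family in $\T$ with class $u$, parametrized by $(W\times\tilde B)/G$.
Its restriction to the $m$-skeleton is an $Np$-sweepout.

Fix a parameter. Call the cell $Q_\alpha$ of the $i$th cube \emph{good} if
$[\alpha]\subset\Lambda$ and $H_\alpha<AL^n$ in the $i$th factor. In that case
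all $e^i_\beta$ with $\beta\in[\alpha]$ equal one point $e\in\tilde X$. Only the
terms with $\beta\in[\alpha]$ meet $\overline{Q_\alpha}$. So on $Q_\alpha$ we
have $z=F_0(\omega)+w_i(e,\omega)=F(e)$, and hence
$\|z\|(Q_\alpha)\le L^{-n}H_\alpha$. A cell that is not good either has
$L^{-n}H_\alpha=A$, or is one of the at most $CNL^{n-1}$ cells along the
boundaries of the cubes.

Apply \eqref{cells}, with $U$ the union of the good cells at the given
parameter. We obtain
\[
\omega_{Np}^k(\T)\le N\big(h_1+CL^{n-1}+Cp\big).
\]

\emph{Conclusion.} The left side is at least $(jL)^k\omega_{Np}(Q)$. As
$j\to\infty$, this is asymptotic to $NL^ka|Q|^{k/n}p^{d/n}$. Dividing by $NL^k$
and passing to the limit gives
\[
a|Q|^{\frac kn}p^{\frac dn}\le\omega_p(Q)+CL^{-k}(r^2L^{n-1}+p).
\]
Let $r_0=C(d)\log^{d-1}(2p)$ be the bound for $r$ in Lemma \ref{split}, and
choose $L$ with $L^{n-1}$ comparable to $p/r_0^2$. The error is then at most
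$Cp^{\frac{d-1}{n-1}}r_0^2$.
\end{proof}

\section{Proof of the Weyl law with remainder}\label{sec:weyl}

Put $\gamma=\frac k{n-1}$, so that $\frac dn-\frac{d-1}{n-1}=\frac\gamma n$. For
$0<\theta\le1$ put $\eps(\theta)=\theta^\gamma\log^b(2/\theta)$.

\begin{lemma}\label{whitney}
Let $0<\ell\le\rho$, and let $V\subset\R^n$ be a bounded open set of inradius at
most $A\rho$. Suppose that $|V\cap N_s(\partial V)|\le As/\rho$ for all $s>0$.
Then there are disjoint cubes $Q_j$ with $2Q_j\subset V$, and integers $p_j$
with $\sum p_j\le|V|\ell^{-n}$, such that
\[
\sum\omega_{p_j}(Q_j)\ge a\ell^{-d}\big(|V|-C(n,A)\eps(\ell/\rho)\big).
\]
\end{lemma}

\begin{proof}
Take the Whitney cubes of $V$ with side $s_j\ge\ell$, and put
$p_j=\lfloor(s_j/\ell)^n\rfloor$. By Theorem \ref{cube} and scaling,
\[
\omega_{p_j}(Q_j)\ge a\ell^{-d}|Q_j|
\big(1-C(\ell/s_j)^\gamma\log^{2d-2}(2s_j/\ell)\big).
\]
The cubes of side $s$ have total volume at most $Cs/\rho$, and the uncovered part
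of $V$ has volume at most $C\ell/\rho$. Now sum over dyadic $s$ between $\ell$
and $C\rho$. If $d\ge2$, then $\gamma<1$ and the largest scale dominates. If
$d=1$, the scales contribute equally, which gives one factor of
$\log(2\rho/\ell)$.
\end{proof}

\begin{lemma}\label{glue}
Let $U_i\subset M$ be finitely many disjoint open sets. Suppose that their
complement $\Sigma$ satisfies $\Vol(N_s(\Sigma))\le As$ for all $s>0$. Suppose
that each $U_i$ lies in the domain of a $(1+\eta)$-bilipschitz chart $\psi_i$,
and that the sets $\psi_i(U_i)$ are disjoint, with union $V$. If $p/A$ is large
enough in terms of $M$, then
\[
\omega_p^k(M)\le(1+\eta)^k\omega_p(V)+C(M)\,p\,(A/p)^\gamma.
\]
\end{lemma}

\begin{proof}
Let $F$ be a $p$-sweepout of $S^n$ that nearly realizes $\omega_p(V)$, and
restrict it to the $dp$-skeleton. By (A3), choose a family $F_0$ in $M$ with the
same class. Put $s=(A/p)^{1/(n-1)}$. Lemma \ref{transplant} gives families $w_i$
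supported in $U_i$ such that $F_0+w_i=(\psi_i^{-1})_\#F$ on
$U_i\setminus N_s(\Sigma)$. Apply Theorem \ref{mass} to $F_0+\sum w_i$, with
$\ell=s$ and $U=M\setminus N_s(\Sigma)$. The error is at most
$C(As^{1-d}+ps^k)\le Cps^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Om$ be either $M$ or a Lipschitz domain in $M$. Let $\rho$ be small, with
$p^{1/n}\rho$ large, and write
\[
\mathcal E=\rho^2+\eps\big(p^{-1/n}/\rho\big).
\]
Choose a maximal $\rho$-separated set $\{y_i\}$ in $M$, and put
\[
U_i=B(y_i,\rho)\setminus\bigcup_{j<i}\overline{B(y_j,\rho)}.
\]
The complement $\Sigma$ of these sets lies in a union of at most $C\rho^{-n}$
spheres of radius $\rho$. Hence
$\Vol(N_s(\Sigma\cup\partial\Om))\le Cs/\rho$ for all $s$.

Normal coordinates $\psi_i$ on $B(y_i,2\rho)$ are $(1+C\rho^2)$-bilipschitz.
Translate them so that their images lie in distinct cells of a grid of side
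$5\rho$, which fills a cube $Q$ of bounded volume. Let
$V=\bigcup\psi_i(U_i\cap\Om)$, so that $|V|=(1+O(\rho^2))\Vol(\Om)$. Put
$\ell=(|V|/p)^{1/n}$.

\emph{Lower bound.} Lemma \ref{whitney} and \eqref{LS2} give
\begin{equation}\label{lower}
\omega_p^k(\Om)\ge a\Vol(\Om)^{\frac kn}p^{\frac dn}(1-C\mathcal E).
\end{equation}
The same argument bounds $\omega_p(M\setminus\overline\Om)$ from below, with
$\Vol(M\setminus\Om)$ in place of $\Vol(\Om)$.

\emph{Upper bound for $\Om=M$.} Let $V'$ be the complement in $Q$ of
$\overline V$ and of the walls of the grid. Then $|V|+|V'|=|Q|$, and Lemma
\ref{whitney} applies to $V'$. Use it together with \eqref{LS} and
\eqref{polya}, noting that $p+\sum p_j\le|Q|\ell^{-n}$. We get
\[
\omega_p(V)+a\ell^{-d}(|V'|-C\mathcal E)\le a\ell^{-d}|Q|.
\]
Hence $\omega_p(V)\le a|V|^{k/n}p^{d/n}(1+C\mathcal E)$. Now apply Lemma
\ref{glue} with $A=C/\rho$. Since
$p(p\rho)^{-\gamma}=p^{d/n}(p^{-1/n}/\rho)^\gamma$, it gives
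\begin{equation}\label{upper}
\omega_p^k(M)\le a\Vol(M)^{\frac kn}p^{\frac dn}(1+C\mathcal E).
\end{equation}

\emph{Upper bound for a domain.} Let
$p'=\lfloor p\Vol(M\setminus\Om)/\Vol(\Om)\rfloor$. By \eqref{restrict} and
\eqref{LS},
\[
\omega_p^k(\Om)\le\omega^k_{p+p'}(M)-\omega_{p'}(M\setminus\overline\Om).
\]
Estimate the first term by \eqref{upper} and the second by the lower bound
above. This gives \eqref{upper} with $\Om$ in place of $M$.

We have shown that $|\Rem_p(\Om)|\le Cp^{d/n}\mathcal E$. Take
$\rho=p^{-\frac\gamma{n(2+\gamma)}}$. Then
$\mathcal E\le Cp^{-\sigma}\log^bp$, where
\[
\sigma=\frac{2\gamma}{n(2+\gamma)}=\frac{2k}{n(2n+k-2)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
For a parallelepiped, part (1) is Theorem \ref{cube}. Let $M$ be a flat torus
with fundamental parallelepiped $Q$. Then \eqref{LS2} and scaling give
$\omega_p^k(M)\ge\omega_p(Q)$. Lemma \ref{glue}, with one set and $\eta=0$,
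gives $\omega_p^k(M)\le\omega_p(Q)+Cp^{\frac{d-1}{n-1}}$. So part (1) follows
from Theorem \ref{cube} in this case too.

For part (2), regard a Euclidean domain as a domain in a large flat torus. When
$M$ is flat, the charts in the proof of Theorem \ref{main} are isometries, so
the term $\rho^2$ in $\mathcal E$ is absent. Keeping $\rho$ fixed, we obtain
$|\Rem_p|\le Cp^{\frac{d-\gamma}n}\log^bp=Cp^{\frac{d-1}{n-1}}\log^bp$.
\end{proof}

\end{document}
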